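# A Haag dual net with the wrong connection between spin and statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Poincaré covariant Bose net on four-dimensional Minkowski space which is additive, Haag dual, nuclear and split, and whose particles all have half-odd spin. Its even part is a Haag dual net of observables with a superselection sector of Bose statistics on which the rotation by $2\pi$ acts as $-\mathbf 1$. Thus the spin–statistics theorem does not follow from the Doplicher–Haag–Roberts axioms, even with nuclearity added, and these axioms do not imply modular covariance. The net arises from standard subspaces, glued along the zeros of two commuting families of entire multipliers.

## Introduction

Every standard subspace $\mathsf V$ of a complex Hilbert space has a pair of modular objects $(\Delta_{\mathsf V},J_{\mathsf V})$, and one would like to know when they act geometrically. Schober [Sc24] gave a normal form for outgoing monotone geodesics $t\mapsto U_t\mathsf V$ and identified those that come from Borchers' Theorem [Bo92]. For a positive generator, $\mathsf V$ is a Hardy space with a multiplicity space $\mathcal M$, the complex structure is $i\cdot\mathrm{sgn}$, and the modular group dilates the momentum.

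In quantum field theory, the lightlike translates of a wedge subspace form such a geodesic. The boosts preserving the wedge act by the same dilations, composed with an orthogonal one-parameter group on $\mathcal M$. The *Bisognano–Wichmann property* says that this group is trivial. It holds for Wightman fields [BiW75] and implies the connection between spin and statistics [GL95]. It is an old question whether that connection follows from the algebraic axioms alone.

It does for massive particles of finite multiplicity [DHR74, BE85], and it does if the modular objects are assumed to act geometrically [GL95, Ku95]. The Bisognano–Wichmann property is known for conformal nets [BGL93] and for asymptotically complete massive theories of finite multiplicity [Mu01].

Streater [St67] found Bose fields of half-odd spin. There, however, the Poincaré representation is not unique, and another choice has the correct spin. The split property excludes this ambiguity [BGL93], and Guido and Longo [GL95] proposed it as the principle from which modular covariance should be derived; see also [LMR16, Sec. 10.3]. None of the examples of non-geometric modular action in [Yn94, Mo18, MN22] is known to combine Poincaré covariance, Haag duality and the split property.

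We answer the question in the negative in the full framework of superselection theory, including Haag duality. Consider a net $\mathcal A$ of von Neumann algebras indexed by the open subsets of $\mathbb R^{1,3}$. As in [DHR74], double cones $\mathcal C$ are closed, and we put $\mathcal A(\mathcal C):=\bigcap_{O\supset\mathcal C}\mathcal A(O)$. We use the following axioms.

- **(A1) Locality.** Algebras of spacelike separated regions commute.
- **(A2) Covariance.** The net is covariant under a positive energy representation $U$ of $\mathbb R^4\rtimes\mathrm{SL}_2(\mathbb C)$ with a unique vacuum $\Omega$ and a mass gap.
- **(A3) Reeh–Schlieder.** $\Omega$ is cyclic for $\mathcal A(O)$ if $O\ne\emptyset$.
- **(A4) Additivity.** $\mathcal A(\bigcup O_i)=\bigvee\mathcal A(O_i)$ if the union is connected.
- **(A5) Haag duality and time-slice property.** $\mathcal A(\mathcal C')'=\mathcal A(\mathcal C)$, and this algebra lies in $\mathcal A(O)$ whenever $O$ contains the base of $\mathcal C$.
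- **(A6) Nuclearity and split property.** For bounded $O$, the map $A\mapsto e^{-\beta H}A\Omega$ on $\mathcal A(O)$ has nuclear norm at most $\exp(C_O\beta^{-n})$ for $\beta\le1$, with $n$ fixed. For $\overline O\subset\tilde O$, the inclusion $\mathcal A(O)\subset\mathcal A(\tilde O)$ is split.

**Main Theorem.** *There are nets $\mathcal A^+$ and $\mathcal A^-$ satisfying* (A1)–(A6)*, each with an isolated mass shell, such that:*

(a) *On the one-particle space of $\mathcal A^\pm$, the rotation by $2\pi$ acts as $\pm\mathbf 1$. So the Bose net $\mathcal A^-$ has particles of half-odd spin only.*

(b) *Neither net has the Bisognano–Wichmann property, and neither is modular covariant.*

(c) *The even part of $\mathcal A^-$ is a net of observables satisfying* (A1)–(A6)*. It has an irreducible covariant DHR sector with statistics parameter $+1$ on which the rotation by $2\pi$ acts as $-\mathbf 1$.*

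The main difficulty is (A5). One can make the local subspaces of an infinite-component field small by multiplying with entire functions that have many zeros. But then the symplectic complements contain functions with poles, and duality fails, by the mechanism of [Yn94].

We restore duality by *gluing*: for each pair of conjugate zeros we admit new functions in half of the available directions. Constant directions would undo the gain in phase space. We let them rotate so quickly that each new function needs a component of very high spin, and such components cannot be localized at low energy.

The gluing is modelled on the construction of unimodular lattices [Ni79] and was suggested by Parimala's quadratic spaces [Pa76]. Entire multipliers of small order go back to Jaffe [Ja67]. The speeds of rotation are chosen inductively and are not explicit. We do not decide whether our nets also satisfy duality for wedges.

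**The paper is organized in three sections and two appendices.** Section 1 describes localization in momentum space. Section 2 introduces the glued nets and proves a phase space estimate and two approximation results. Section 3 chooses the gluing data and proves the Main Theorem. The appendices contain the complex analysis.

## 1 Localization in momentum space

This section sets up a free field of mass one that contains all integer spins and an infinite multiplicity space. Throughout, $C$ denotes a constant that may change from line to line.

### 1.1 Functions on the Lorentz group

We identify $p\in\mathbb C^4$ with the matrix $\begin{pmatrix}p_0+p_3&p_1-ip_2\\p_1+ip_2&p_0-p_3\end{pmatrix}$. The complex Lorentz group
$$L_{\mathbb C}=(\mathrm{SL}_2(\mathbb C)\times\mathrm{SL}_2(\mathbb C))/\{\pm(\mathbf 1,\mathbf 1)\}$$
acts by $p\mapsto gp\tilde g^\top$. For $\Lambda=(g,\tilde g)$ we put $|\Lambda|=\|g\|\|\tilde g\|$ and $p=p(\Lambda)=g\tilde g^\top$.

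On the real form $L=\{(g,\pm\bar g)\}\cong\mathrm{SO}(1,3)$ we write $\epsilon$ for the sign $\pm$. The map $p$ sends $L$ onto both sheets of the hyperboloid $p\cdot p=1$. Its fibres are the cosets $\Lambda K$ of the rotation group $K$, and
$$\epsilon=\operatorname{sgn}p_0,\qquad |p_0|\le|\Lambda|\le2|p_0|.$$
For $s^2=w\ne0$ and $d_s=\operatorname{diag}(s,s^{-1})$, we have the complex boosts $\mathsf b(w)=(d_s,d_s)$ and rotations $\mathsf r(w)=(d_s,d_s^{-1})$. For real $w$, the boost $\mathsf b(w)$ lies in $L$ and has $\epsilon=\operatorname{sgn}w$. Let $\mathcal P$ be the algebra of polynomial functions on $L_{\mathbb C}$.

Let $\mathcal S$ be the space of functions $\phi$ on $\mathbb R^4$ such that $\phi$ and its Fourier transform are $O(e^{-t|\cdot|^{1/2}})$ for every $t$. Let $\mathcal D(O)$ consist of the elements of $\mathcal S$ with compact support in $O$, and put $\mathcal D=\mathcal D(\mathbb R^4)$. We use the following standard facts (cf. [Bj66]).

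- The algebra $\mathcal S$ is invariant under affine maps, derivatives, multiplication by polynomials and the Fourier transform.
- $\mathcal D$ lies in the Gevrey class of order $2$ and contains all compactly supported Gevrey functions of order $3/2$. In particular, it contains partitions of unity.

We write $\hat f(p)=\int e^{ip\cdot x}f(x)\,dx$ and $\mathcal C_R=\{|x_0|+|\vec x|\le R\}$. By covariance, statements about double cones need only be proved for the $\mathcal C_R$.

**Lemma 1.1.** *If $u,u'\in\mathcal P$ and $f,f'\in\mathcal D$ have spacelike separated supports, then $\int_L\epsilon\,\overline{u\hat f}\,u'\hat f'\,d\Lambda=0$.*

*Proof.* The average of $\bar uu'$ over $\Lambda K$ is a polynomial in $p$. So the claim is the locality of the scalar free field and its derivatives. ∎

**Definition 1.2.** A function $\xi\in L^2(L)$ is *localized* in $\mathcal C$ if $\int_L\epsilon\,\overline{u\hat f}\,\xi\,d\Lambda=0$ for all $u\in\mathcal P$ and $f\in\mathcal D(\mathcal C')$.

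The following theorem is proved in Appendix A.

**Theorem 1.3 (Paley–Wiener theorem for all spins).** *There are $\theta\in(0,1)$ and subspaces $\mathcal P_n\subset\mathcal P$ of dimension $O(n^5)$ such that the following holds for all $R$ and all $\xi\in L^2(L)$ localized in $\mathcal C_R$.*

(a) *If $e^{|\Lambda|^{1/4}}\xi\in L^2$ and $O$ contains the base of $\mathcal C_R$, then $\xi$ is a limit, in this weighted norm, of finite sums of functions $u\hat f$ with $f\in\mathcal D(O)$.*

(b) *We have $\xi=\sum_{n\ge0}\xi^{(n)}$ with $\xi^{(n)}\in\mathcal P_n$ depending linearly on $\xi$, and*
$$|\xi^{(n)}(\Lambda)|\le C^{n+1}n^{-\theta n}|\Lambda|^{2n}\|\xi\|\qquad(\Lambda\in L_{\mathbb C}),$$
*where $C$ depends only on $R$. So $\xi$ is entire, and with $c=2/\theta$,*
$$|\xi(\Lambda)|\le C\exp(C|\Lambda|^c)\|\xi\|.$$

(c) *For $\Lambda_1,\Lambda_2\in L$ write $p(\Lambda_1\mathsf b(w)\Lambda_2)=wp^++p^0+w^{-1}p^-$. If $\xi$ is bounded on $L$, then*
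$$|\xi(\Lambda_1\mathsf b(w)\Lambda_2)|\le\|\xi\|_\infty\exp\big(R|\vec p^{\,+}||\operatorname{Im}w|+R|\vec p^{\,-}||\operatorname{Im}w^{-1}|\big).$$

### 1.2 The one-particle space

Let $\mathcal E=L^2(L\times\mathbb C^2,\ \mathbb C^2\otimes\mathbb C^2)$, with variables $(\Lambda,y)$, and set
$$(U(x,h)\xi)(\Lambda,y)=e^{ip\cdot x}\,\xi\big((h,\bar h)^{-1}\Lambda,\ h^{-1}y\big).$$
As in [Sc24], we give $\mathcal E$ the new complex structure $I=i\epsilon$, and we call the resulting Hilbert space $\mathcal H$. Its scalar product is $\operatorname{Re}\langle\xi,\eta\rangle+i\operatorname{Im}\langle\xi,\epsilon\eta\rangle$. On $\mathcal H$, the representation $U$ has mass one and positive energy $H=|p_0|$. The rotation $U(0,-\mathbf 1)$ by $2\pi$ is the reflection $y\mapsto-y$.

All our subspaces will be complex subspaces of $\mathcal E$. The symplectic complement in $\mathcal H$ of such a subspace $\mathsf M$ is $\mathsf M'=\epsilon\mathsf M^\perp$. If $E$ is the projection onto $\mathsf M'$, then
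$$\|Ee\|=\operatorname{dist}(\epsilon e,\mathsf M).\tag{1}$$

**Definition 1.4.** Let $\mathcal T(O)$ be the span of the functions $u(\Lambda)\hat f(p)\phi(y)v$ with $u\in\mathcal P$, $f\in\mathcal D(O)$, $\phi\in\mathcal S$ and $v\in\mathbb C^2\otimes\mathbb C^2$. We call $\xi\in\mathcal E$ *localized* in $\mathcal C$ if $\xi\in\mathcal T(\mathcal C')'$.

In that case, the components of $\xi(\cdot,y)$ are localized in $\mathcal C$ for almost every $y$.

## 2 Constructing local nets by gluing

We now deform the net $\mathcal T$ by multipliers that commute with $U$.

### 2.1 Two commuting families of multipliers

Put $[y,y']=y_1y_2'-y_2y_1'$ and
$$(\mathcal F\phi)(y)=(2\pi)^{-2}\int_{\mathbb C^2}e^{i\operatorname{Re}[y,y']}\phi(y')\,dy'.$$
This is a unitary involution commuting with $\mathrm{SL}_2(\mathbb C)$. It transforms the multiplication operator $W(k)=e^{i\operatorname{Re}[k,y]}$ into the translation by $k$.

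For $\Lambda=(g,\tilde g)$, let $o$ and $\tilde o$ be the first columns of $g$ and $\tilde g$. Define the following polynomials on $L_{\mathbb C}\times\mathbb C^2$:
$$X_1=[o,y][\tilde o,\bar y],\qquad Y_1=[o,y]^2,\qquad\tilde Y_1=[\tilde o,\bar y]^2.$$
Let $X_2,Y_2,\tilde Y_2$ be their conjugates under $\mathcal F$. These are differential operators in $y$.

For $\Lambda\in L$ put $a_1=[o,y]$ and $a_2=\mathcal Fa_1\mathcal F$. The operator $a_2$ generates the translations along $\mathbb Co$, which leave $a_1$ invariant. So $a_1$ and $a_2$ are strongly commuting normal operators, and
$$X_j=\epsilon|a_j|^2,\qquad Y_j=a_j^2,\qquad\tilde Y_j=Y_j^*,\qquad Y_j\tilde Y_j=X_j^2.$$
The six operators commute with $U$ and preserve every $\mathcal T(O)$.

**Definition 2.1.** A continuous matrix-valued function $\Phi$ of $X_1,X_2,Y_1,Y_2$ is *admissible* if $\|\Phi\|\le C\exp(C|X_1|^{1/20}+C|X_2|^{1/20})$.

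Set $\|\phi\|_*=\|e^{|y|^{1/4}}\phi\|+\|e^{|y|^{1/4}}\mathcal F\phi\|$. We have $|X_1|^{1/20}\le|\Lambda|^{1/10}+|y|^{1/5}$ and $e^{s+t}\le e^{2s}+e^{2t}$. Hence every admissible $\Phi$ satisfies
$$\|\Phi(\Lambda)\phi\|\le Ce^{|\Lambda|^{1/4}}\|\phi\|_*\qquad(\Lambda\in L).\tag{2}$$
In particular, $\Phi$ is defined on $\mathcal T(\mathbb R^4)$.

### 2.2 Gluing along the zeros

Put $z_n=in^{20}$ and, for $J\subset\mathbb N=\{1,2,\dots\}$,
$$D_J(x)=\prod_{n\in J}(1-x/z_n),\qquad D_J^*(x)=\prod_{n\in J}(1-x/\bar z_n),\qquad D=D_{\mathbb N}.$$
Then $|D(x)|\le\exp(C|x|^{1/20})$ on $\mathbb C$. On $\mathbb R$, every factor has modulus at least $1$.

For $N\in\mathbb N$ we define the self-adjoint matrices
$$S_N=\begin{pmatrix}0&\tilde Y^N\\Y^N&0\end{pmatrix},\qquad\Pi_N^\pm=X^N\pm S_N.$$
Since $S_N^2=X^{2N}$, they satisfy
$$\Pi_N^+\Pi_N^-=0,\qquad(\Pi_N^+)^2+(\Pi_N^-)^2=4X^{2N}.\tag{3}$$

**Definition 2.2.** Fix *gluing exponents* $N_{n,j}\in\mathbb N$ for $n\in\mathbb N$ and $j=1,2$. For $0\le r\le s\le\infty$ with $r$ finite, let $\mathcal G^j_{r,s}$ consist of the following $2\times2$ matrices, evaluated at $(X_j,Y_j,\tilde Y_j)$:

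1. $D(X)$;
2. the *glued* multipliers $\dfrac{D(X)}{X-z_n}\Pi^+_{N_{n,j}}$ and $\dfrac{D(X)}{X-\bar z_n}\Pi^-_{N_{n,j}}$ for $n\le r$;
3. the *free* multipliers $\dfrac{D(X)}{X-z_n}$ and $\dfrac{D(X)}{X-\bar z_n}$ for $r<n\le s$.

Let $\mathsf V_{r,s}(O)$ be the closed span of the spaces $(G^1\otimes G^2)\mathcal T(O)$ with $G^j\in\mathcal G^j_{r,s}$. We set
$$\mathsf V_r=\mathsf V_{r,r},\qquad\mathsf V(O)=\overline{\textstyle\bigcup_r\mathsf V_r(O)},\qquad\mathsf M_r(\mathcal C)=\mathsf V_{r,\infty}(\mathcal C')'.$$
We define $\hat{\mathsf M}_r(\mathcal C)\supset\mathsf M_r(\mathcal C)$ in the same way as $\mathsf M_r(\mathcal C)$, but omitting the glued multipliers.

The spaces $\mathsf V_{r,s}$ and $\mathsf M_r$ depend only on the exponents with $n\le r$. The space $\hat{\mathsf M}_r$ does not depend on them at all.

**Proposition 2.3.** *For any gluing exponents, the net $\mathsf V$ is covariant, additive and local, and $\mathsf V(O)+I\mathsf V(O)$ is dense for $O\ne\emptyset$.*

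*Proof.* Covariance is clear, and additivity follows from partitions of unity.

Let $G,G'\in\mathcal G^j_{r,r}$. The product $G^*G'$ contains the factor $D^*D$, which has a simple zero at every $z_n$ and $\bar z_n$. A double pole can occur only for the two glued multipliers with the same $n$, and then $G^*G'=0$ by (3). So $G^*G'$ is a polynomial matrix times an entire function of $X_j$ that is $O(\exp(C|X_j|^{1/20}))$. Its Taylor polynomials obey a common bound of this form and preserve $\mathcal T(O)$. Locality now follows from Lemma 1.1, (2) and dominated convergence.

By positivity of the energy and the Reeh–Schlieder argument, it remains to show that $\mathsf V_0(\mathbb R^4)=\mathcal E$. Put $\Phi=D(X_1)D(X_2)$. If $\xi\perp\mathsf V_0(\mathbb R^4)$, then varying $u$ and $f$ shows that the components of $\xi(\Lambda)$ are orthogonal to $\Phi(\Lambda)\mathcal S$ for almost every $\Lambda$. In linear coordinates $(a_1,b)$ on $\mathbb C^2$, the operator $\Phi(\Lambda)$ is the tensor product of a multiplier in $a_1$ and a Fourier multiplier in $b$. Neither has zeros, so $\Phi(\Lambda)\mathcal S$ is dense and $\xi=0$. ∎

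### 2.3 A phase space estimate

Put $T=e^{-|\Lambda|^{1/2}}$, and write $s_k$ for singular values.

**Proposition 2.4.** *There is $\kappa>0$ such that the following holds for all $r$ and $R$.*

(a) *If $\xi\in\hat{\mathsf M}_r(\mathcal C_R)$, then $T(1+X_1^2+X_2^2)^m\xi\in\mathcal E$ for every $m$.*

(b) *$s_k\big(T|_{\hat{\mathsf M}_r(\mathcal C_R)}\big)\le C_{r,R}\,e^{-k^\kappa}$.*

*Proof.* Let $\xi\in\hat{\mathsf M}_r(\mathcal C_R)$. By partial fractions, $\xi$ is symplectically orthogonal to
$$\frac D{P_1}(X_1)\,\frac D{P_2}(X_2)\,\mathcal T(\mathcal C_R')$$
whenever the $P_j$ are finite subproducts of $D_{>r}D^*_{>r}$. By dominated convergence, the same holds for infinite subproducts. Put
$$\eta=B\xi,\qquad B=\prod_{j=1,2}\frac{D^*_{\le r}}{D_{(r,2r]}}(X_j).$$
The operator $B$ is bounded and boundedly invertible, and it commutes with $T$ and the $X_j$. Taking $P_j=D_{>r}D^*_J$ for finite sets $J$, we see that $\eta$ and all $\eta/(X_j-z_n)$ with $n>2r$ are localized in $\mathcal C_R$. By Theorem 1.3(b), for almost every $y$ the entire function $\eta(\cdot,y)$ vanishes on $\{X_1=z_n\}$ for all $n>2r$.

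Fix such a $y\ne0$ and $\Lambda=(g,\pm\bar g)\in L$. Let $a$ and $a'$ be the brackets of the two columns of $g$ with $y$. Then $|a|^2+|a'|^2\ge|y|^2/|\Lambda|$. One of the numbers $b=2a'$ and $b=2(a+a')$ satisfies $|b|\ge\max(|a|,|a'|)$. Let $Z$ be the real nilpotent matrix with first column $(0,2)$ or $(2,2)$, respectively. On the curve $\Lambda(w)=\Lambda\cdot(\mathbf 1+wZ,\mathbf 1+wZ)$ we have
$$X_1=\pm(a+wb)(\bar a+w\bar b).$$
For $n^{20}\le|b|^2$, the equation $X_1=z_n$ therefore has a root with $|w|\le2$. So $\eta(\Lambda(w),y)$ has at least $|b|^{1/10}-2r-1$ zeros in that disc. Jensen's inequality on $|w|\le6$ and Theorem 1.3(b) give
$$|\eta(\Lambda,y)|\le C\exp\Big(C|\Lambda|^c-\big(|y|^2/2|\Lambda|\big)^{1/20}\Big)\|\eta(\cdot,y)\|.$$

Put $\gamma=1/(40c)$. For $\rho\ge1$, let $\chi_\rho$ and $P_\rho$ be the indicator functions of $\{|\Lambda|\le\rho^\gamma\}$ and $\{|y|\le\rho\}$. The volume of the first set grows polynomially, so
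$$\|\chi_\rho(1-P_\rho)\eta\|\le Ce^{-\rho^\gamma}\|\eta\|.\tag{4}$$
By symmetry, (4) also holds for $\mathcal F\eta$. Since $T\le e^{-\rho^{\gamma/2}}$ where $\chi_\rho=0$, and $|X_1|\le|\Lambda||y|^2$, part (a) follows.

For (b), estimate (4) shows that $T\eta$ is within $Ce^{-\rho^{\gamma/2}}\|\eta\|$ of $T\chi_\rho P_\rho\mathcal FP_\rho\mathcal F\eta$. We make two further approximations.

- We replace $\eta$ by $\sum_{n\le\rho}\eta^{(n)}$, using Theorem 1.3(b) and $2\gamma<\theta/2$.
- We replace the exponential in the kernel of $P_\rho\mathcal FP_\rho$ by its Taylor polynomial of degree $\lceil10\rho^2\rceil$.

Each costs at most $Ce^{-\rho}\|\eta\|$. The result lies in a fixed subspace of dimension $O(\rho^{d})$, with $d$ an absolute constant. This proves (b). ∎

### 2.4 Approximating symplectic complements

The first result shows that the free multipliers leave no room for a failure of duality.

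**Proposition 2.5.** *If $O$ contains the base of $\mathcal C$, then $\mathsf M_r(\mathcal C)\subset\mathsf V_r(O)$.*

*Proof.* Let $\xi\in\mathsf M_r(\mathcal C_R)$. We may replace $\xi$ by $\hat f\xi$, with $f\in\mathcal D$ close to a delta function, at the cost of increasing $R$ slightly. By Proposition 2.4(a), $\xi$ then lies in the domain of all the operators $e^{t|\Lambda|^{1/4}}(1+X_1^2+X_2^2)^m$.

*Step 1: Decomposition.* Write $F_J=D_J^*D_J$. By (3), the two glued multipliers at $z_n$ and $\bar z_n$ satisfy
$$\sum GG^*=\frac{4X^{2N_{n,j}}F_{\mathbb N}(X)}{X^2+n^{40}}.$$
The polynomials $F_{\le r}$ and $X^{2N_{n,j}}F_{\le r}/(X^2+n^{40})$, $n\le r$, have no common zero. We apply Bézout's identity for $j=1,2$ and take the tensor product. This gives polynomials $c_G(X_1,X_2)$ with
$$\sum_Gc_G\,GG^*=F:=F_{>r}(X_1)F_{>r}(X_2),$$
where $G$ runs through $\mathcal G^1_{r,r}\otimes\mathcal G^2_{r,r}$. The operators $F^{-1}G^*$ are bounded, and
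$$\xi=\sum_GGc_G\,q_G,\qquad q_G=F^{-1}G^*\xi.$$

Each $q_G$ is localized in $\mathcal C_R$. Indeed, divide $G$ by a finite subproduct of $F$. By partial fractions, the result maps $\mathcal T(\mathcal C_R')$ into $\mathsf V_{r,\infty}(\mathcal C_R')$, and we can pass to the limit.

Let $\omega(x)=(1+x^2)^m|D(x)|$, with $m$ so large that $\|Gc_G\|\le C\omega(X_1)\omega(X_2)$. Put
$$\|q\|_{(t)}=\|e^{t|\Lambda|^{1/4}}\omega(X_1)\omega(X_2)q\|.$$
Since $\omega(X_1)\omega(X_2)F^{-1}G^*$ is polynomially bounded, $q=q_G$ has $\|q\|_{(t)}<\infty$ for all $t$. It suffices to approximate $q$ by elements of $\mathcal T(O)$ in the norm $\|\cdot\|_{(0)}$.

*Step 2: Mollification.* For $s>0$,
$$0\le\frac d{ds}\log\omega(s^2)=\frac{4ms^3}{1+s^4}+\sum_n\frac{2s^3}{s^4+n^{40}}\le Cs^{-9/10}.$$
Hence $|\log\omega(|a+b|^2)-\log\omega(|a|^2)|\le C|b|^{1/10}$. The operator $W(k)$ commutes with $a_1$ and shifts $a_2$ by $\pm[o,k]$. Therefore
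$$\|W(k)q\|_{(t)}\le Ce^{|k|^{1/4}}\|q\|_{(t+1)},\qquad\lim_{k\to0}\|W(k)q-q\|_{(t)}=0.$$
Let $\chi\in\mathcal D$ with $\chi(0)=1$. Writing $\chi(\delta y)$ as an integral of the operators $W(\delta k)$, we get $\chi(\delta y)q\to q$ in all these norms as $\delta\to0$. The same holds for $\mathcal F\chi(\delta y)\mathcal F$. So we may replace $q$ by $Aq$, where
$$A=\mathcal F\chi(\delta'y)\mathcal F\chi(\delta y).$$

The operator $A$ preserves $\mathcal S$. It is compact from $L^2(\mathbb C^2)$ to the norm $\|\cdot\|_*$, because $e^{|y|^{1/4}}A$ and $e^{|y|^{1/4}}\mathcal FA$ have square integrable kernels. By (2), $Aq$ is thus a $\|\cdot\|_{(0)}$-limit of finite sums $\sum q_i(\Lambda)\phi_i(y)v_i$. Here $\phi_i\in\mathcal S$, the $q_i$ are localized in $\mathcal C_R$, and $e^{|\Lambda|^{1/4}}q_i\in L^2$. Theorem 1.3(a) and (2) finish the proof. ∎

The second result is the key to duality. On the complement of a double cone, a glued multiplier with a large exponent is almost as good as a free one. It is proved in Appendix B.

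**Theorem 2.6 (Division theorem).** *Let $\Phi$ be admissible, $z\in\mathbb C\setminus\mathbb R$ and $\tau\in\mathcal T(\mathcal C')$. Fix a sign, and let $\Pi_N=\Pi_N^\pm(X_1,Y_1,\tilde Y_1)\otimes\mathbf 1$. Then the distance of $\Phi(X_1-z)^{-1}\tau$ from*
$$\Phi\,\mathcal T(\mathcal C')+\Phi(X_1-z)^{-1}\Pi_N\mathcal T(\mathcal C')$$
*tends to $0$ as $N\to\infty$.*

**Corollary 2.7.** *Let the exponents with $n\le r$ be given. Suppose that finitely many inequalities*
$$\operatorname{dist}\big(e,\mathsf V_{r,s}(\mathcal C')\big)<\delta$$
*hold, each with its own $e$, $\mathcal C$, $\delta$ and $s>r$. Then $N_{r+1,1}$ and $N_{r+1,2}$ can be chosen so that all of them hold with $\mathsf V_{r+1,s}$ in place of $\mathsf V_{r,s}$.*

*Proof.* Each inequality is witnessed by a finite sum of vectors $(G^1\otimes G^2)\tau$. Consider the terms in which $G^1$ is a free multiplier with $n=r+1$. Apply Theorem 2.6 to them with $\Phi=D(X_1)\otimes G^2$. For large $N_{r+1,1}$, this replaces them, up to a small error, by finitely many terms in which $G^1$ is $D$ or a glued multiplier.

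Now fix $N_{r+1,1}$ and treat the second factor in the same way. Theorem 2.6 applies to it after conjugation with $\mathcal F$ and the flip of $\mathbb C^2\otimes\mathbb C^2$. ∎

## 3 A Haag dual net with the wrong statistics

We first fix the gluing exponents and then pass to Fock space.

### 3.1 Choosing the exponents

**Theorem 3.1 (A Haag dual net of standard subspaces).** *There are gluing exponents and $\kappa'>0$ such that the following holds for all $R>0$.*

(a) *$\mathsf V(\mathcal C_R')'\subset\mathsf V(O)$ whenever $O$ contains the base of $\mathcal C_R$. In particular, $\mathsf V(\mathcal C_R')'=\bigcap_{O\supset\mathcal C_R}\mathsf V(O)$.*

(b) *$s_k\big(T|_{\mathsf V(\mathcal C_R')'}\big)\le C_R\,e^{-k^{\kappa'}}$.*

*Proof.* It suffices to treat an enumeration $R_1,R_2,\dots$ of the positive rationals. Let $\hat E_{r,m}$, $E_{r,m}$ and $E_m$ be the projections onto $\hat{\mathsf M}_r(\mathcal C_{R_m})$, $\mathsf M_r(\mathcal C_{R_m})$ and $\mathsf V(\mathcal C_{R_m}')'$.

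*Step 1: A common basis.* Enumerate the operators $T\hat E_{r,m}$ as $B_1,B_2,\dots$. Let $u_{l,i}$ be the $i$-th left singular vector of $B_l$, and let $(u_{0,i})_i$ be an orthonormal basis of $\mathcal E$. Apply the Gram–Schmidt process to these vectors in the order of increasing $l+i$.

We obtain an orthonormal basis $(v_k)$ in which $v_k$ is orthogonal to the first $\sqrt k-l-3$ left singular vectors of $B_l$. We may assume $\kappa\le1$. By Proposition 2.4(b), there are $k_1<k_2<\cdots$ with
$$\|\hat E_{r,m}Tv_k\|\le e^{-k^{\kappa/3}}\qquad(k\ge k_r,\ m\le r).\tag{5}$$
None of these choices involves the gluing exponents. Put $\delta_r=e^{-k_{r+1}}$, and fix a dense sequence $(e_i)$ in $\mathcal E$.

*Step 2: The induction.* We choose the exponents so that
$$\|E_me\|\le\|E_{r,m}e\|+\delta_r\tag{6}$$
for all $m\le r$ and all $e$ in the finite set
$$\{Tv_k:k_r\le k<k_{r+1}\}\cup\{(1-E_{r,m})e_i:i\le r\}.$$

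Choose $N_{1,1}$ and $N_{1,2}$ arbitrarily, and suppose that the exponents with $n\le r$ have been chosen. They determine these finite sets. By (1), for each such $m$ and $e$ there is a finite $s>r$ with
$$\operatorname{dist}\big(\epsilon e,\mathsf V_{r,s}(\mathcal C_{R_m}')\big)<\|E_{r,m}e\|+\delta_r.$$
We add these inequalities to those from earlier stages whose index $s$ still exceeds $r$. The list is finite, so Corollary 2.7 provides exponents for $n=r+1$ that preserve all of them. At stage $s$, such an inequality is a statement about $\mathsf V_{s,s}\subset\mathsf V$. By (1), it then gives (6).

*Step 3: Conclusion.* Let $\xi\in\mathsf V(\mathcal C_{R_m}')'$. For $r\ge\max(i,m)$, estimate (6) gives
$$|\langle e_i,\xi-E_{r,m}\xi\rangle|=|\langle E_m(1-E_{r,m})e_i,\xi\rangle|\le\delta_r\|\xi\|.$$
So $E_{r,m}\xi\to\xi$ weakly. By Proposition 2.5, all $E_{r,m}\xi$ lie in $\mathsf V(O)$, and hence so does $\xi$. The reverse inclusion in the last claim of (a) is locality.

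Finally, (5) and (6) give $\|E_mTv_k\|\le2e^{-k^{\kappa/3}}$ for $k\ge k_m$. This implies (b) with $\kappa'=\kappa/4$. ∎

### 3.2 Second quantization

We keep these exponents from now on. Let $\mathcal H^\pm$ be the subspaces of functions that are even, respectively odd, in $y$. The reflection $U(0,-\mathbf 1)$ preserves every $\mathsf V(O)$. So the nets $\mathsf V^\pm(O)=\mathsf V(O)\cap\mathcal H^\pm$ inherit Proposition 2.3 and Theorem 3.1, with complements taken in $\mathcal H^\pm$.

For a closed real subspace $\mathsf W$, let $\mathcal R(\mathsf W)$ be the von Neumann algebra generated by its Weyl operators on the bosonic Fock space. We use three known results.

1. The map $\mathcal R$ preserves intersections and spans, and $\mathcal R(\mathsf W)'=\mathcal R(\mathsf W')$. The vacuum is cyclic if and only if $\mathsf W+I\mathsf W$ is dense. For standard $\mathsf W$, the modular group is the second quantization of $\Delta_{\mathsf W}^{it}$ [Ar63, EO73].

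2. Let $\Gamma$ be a conjugation commuting with $H$, and let $\mathsf W=(1+\Gamma)\mathcal L_1+(1-\Gamma)\mathcal L_2$ with closed, complex, $\Gamma$-invariant subspaces $\mathcal L_i$. Suppose the operators $T_i=e^{-\beta H}|_{\mathcal L_i}$ are of trace class and have norm less than $1$. Then $A\mapsto e^{-\beta H}A\Omega$ on $\mathcal R(\mathsf W)$ has nuclear norm at most $\prod_i\det(1-|T_i|)^{-2}$ ([BuW86], [BJ87, Thm. 2.1]).

3. For an irreducible local net in a vacuum representation, the nuclearity bound in (A6) implies the split property [BDF87].

**Theorem 3.2.** *The nets $\mathcal A^\pm(O)=\mathcal R(\mathsf V^\pm(O))$ satisfy* (A1)–(A6).

*Proof.* The energy-momentum spectrum is that of a free theory of mass one. So (A1)–(A5) follow from the first result, Proposition 2.3 and Theorem 3.1(a). The nets are irreducible because $\mathsf V^\pm(\mathbb R^4)=\mathcal H^\pm$.

Let $O$ be bounded and $\mathsf W=\mathsf V^\pm(O)$. We have $H\ge1$ and $\|e^{-\beta H}T^{-1}\|\le e^{1/(2\beta)}$. By locality and Theorem 3.1(b), the singular values of $e^{-\beta H}|_{\mathsf W}$ satisfy
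$$s_k\le\min\big(e^{-\beta},\ Ce^{1/(2\beta)-k^{\kappa'}}\big).$$
Hence $\sum_ks_k\le C\beta^{-1/\kappa'}$ for $\beta\le1$.

We apply the second result to $\mathsf W\oplus\overline{\mathsf W}\subset\mathcal H^\pm\oplus\overline{\mathcal H^\pm}$. Here $\Gamma$ is the flip, and $\mathcal L_1,\mathcal L_2$ are the complex spans of the vectors $(\xi,\bar\xi)$ and $(\xi,-\bar\xi)$, respectively, with $\xi\in\mathsf W$. Both $T_i$ are complexifications of the real linear map $e^{-\beta H}|_{\mathsf W}$, so they have the singular values $s_k$, each counted twice. The logarithm of the nuclear norm is therefore at most
$$8(1-e^{-\beta})^{-1}\sum_ks_k\le C\beta^{-1-1/\kappa'}.$$
Restricting to $\mathcal R(\mathsf W)\otimes\mathbf 1$ gives the bound in (A6). The third result gives the split property. ∎

### 3.3 Spin, statistics and the modular group

*Proof of the Main Theorem.* (a) The one-particle space is $\mathcal H^\pm$, and there $U(0,-\mathbf 1)=\pm\mathbf 1$.

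(b) Let $W=\{x_3>|x_0|\}$, with boosts $B_t=U(0,d_{e^{t/2}})$. By Proposition 2.3, the subspace $\mathsf V^\pm(W)$ is standard. Choose nonzero $f\in\mathcal D(W)$ and $v$, and a nonzero $\phi\in\mathcal D$ of the right parity supported in $\{1\le|y_1|\le2\}$. Then
$$0\ne\xi:=D(X_1)D(X_2)\hat f\phi v\in\mathsf V^\pm(W).$$
The vector $\xi$ is a limit of differential operators in $y$ applied to $\hat f\phi v$. So it is also supported in $\{1\le|y_1|\le2\}$, and $\langle\xi,B_t\xi\rangle_{\mathcal H}=0$ for $|t|>2\log2$.

Suppose $B_t$ were a multiple of the modular flow in the sense that $B_t=\Delta^{\mp it/2\pi}$. Since $\xi\in\operatorname{dom}\Delta^{1/2}$, the function $t\mapsto\langle\xi,B_t\xi\rangle_{\mathcal H}$ would be the continuous boundary value of a holomorphic function on a strip. It would then vanish identically, which is false at $t=0$. So the Bisognano–Wichmann property fails.

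Modular covariance means that the modular group of each wedge moves all local algebras as the corresponding boosts do. By [GL95, Prop. 2.4], it yields a covariant representation with the Bisognano–Wichmann property. By [BGL93, Sec. 3], a split net has only one covariant representation fixing the vacuum. So modular covariance fails too.

(c) On the Fock space of $\mathcal H^-$, the rotation by $2\pi$ is the parity of the particle number. Let $\mathcal A^-_{\rm ev}(O)$ be the even part of $\mathcal A^-(O)$, and let $\mathcal B(O)$ be its restriction to the even subspace. Every $\mathcal A^-(O)$ with $O\ne\emptyset$ contains an odd self-adjoint unitary $\psi_O$, namely the sign of a nonzero field operator. Hence
$$\mathcal A^-(O)=\mathcal A^-_{\rm ev}(O)+\mathcal A^-_{\rm ev}(O)\psi_O.$$
The net $\mathcal B$ inherits (A1)–(A3), the time-slice property and the nuclearity bound.

For (A4), let $O=\bigcup O_i$ be connected, and put $\mathcal N=\bigvee\mathcal A^-_{\rm ev}(O_i)$ and $\psi_i=\psi_{O_i}$. If $O_i\cap O_j\ne\emptyset$, then
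$$\psi_i\psi_j=(\psi_i\psi_{O_i\cap O_j})(\psi_{O_i\cap O_j}\psi_j)\in\mathcal N.$$
By connectedness, $\psi_i\psi_j\in\mathcal N$ for all $i,j$. So for fixed $i$, the space $\mathcal N+\mathcal N\psi_i$ is a von Neumann algebra containing every $\mathcal A^-(O_j)$. It follows that $\mathcal N=\mathcal A^-_{\rm ev}(O)$. In particular, $\mathcal B$ is irreducible and hence split.

For Haag duality, let $A\in\mathcal B(\mathcal C')'$ and $\psi=\psi_{\mathcal C'}$. Extend $A$ to the odd subspace by $\psi A\psi$. The extension is even and commutes with $\psi$ and with $\mathcal A^-_{\rm ev}(\mathcal C')$. So it lies in $\mathcal A^-(\mathcal C')'=\mathcal A^-(\mathcal C)$, and $A\in\mathcal B(\mathcal C)$.

The representation of $\mathcal B$ on the odd subspace is covariant with positive energy, and the rotation by $2\pi$ acts there as $-\mathbf 1$. For every bounded $O$, it is equivalent to the localized automorphism $\operatorname{Ad}\psi_O$. So it is an irreducible DHR sector. Its statistics operator is $(\psi_{O_1}\psi_{O_2})^2$ for spacelike separated $O_1,O_2$, and this equals $\mathbf 1$ by (A1). ∎

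**Remark 3.3.** The translates of $\mathsf V^\pm(W)$ along $e_0+e_3$ form an outgoing monotone geodesic of Borchers-type in the sense of [Sc24]. The group $\Delta^{it}B_{2\pi t}$ commutes with these translations and preserves $\mathsf V^\pm(W)$. By [Sc24, App. B.3], it is an orthogonal one-parameter group on the multiplicity space. Part (b) shows that (A1)–(A6) do not force this group to be trivial.

## A Localized functions are entire

This appendix proves Theorem 1.3.

*Step 1: Bounded spin.* Let $\xi_\ell$ be the component of spin $\ell$ of $\xi$ under right translations by $K$. The character $\chi_\ell$ extends to an element of $\mathcal P$. So $(2\ell+1)\chi_\ell(\Lambda^{-1}\Lambda')$ is a finite sum $\sum u_i(\Lambda)u_i'(\Lambda')$ with $u_i,u_i'\in\mathcal P$, and
$$\xi_\ell=\sum_iu_i\,g_i(p),\qquad g_i(p(\Lambda))=\int_K(u_i'\xi)(\Lambda k)\,dk.$$
Write $g_i=g_{i0}(\vec p)+p_0g_{i1}(\vec p)$. The tempered Klein–Gordon solution $\int\epsilon e^{-ip\cdot x}g_i\,d^3p/|p_0|$, integrated over both sheets, vanishes on $\mathcal C_R'$. Its Cauchy data are multiples of the Fourier transforms of $g_{i1}$ and $g_{i0}$. Hence $g_i$ is the Fourier transform of a distribution supported in the base of $\mathcal C_R$.

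Convolving these distributions with an approximate identity in $\mathcal D$ proves (a) for $\xi_\ell$. The weight is $K$-invariant, so (a) follows in general.

By the Paley–Wiener–Schwartz theorem, a localized function of bounded spin is entire and bounded by $C|\Lambda|^me^{R|\operatorname{Im}\vec p|}$ for some $m$. The Phragmén–Lindelöf principle in the two half-planes of $w$ gives (c) for such functions.

*Step 2: Part (b) with the supremum norm.* Let $\|\xi\|_\infty\le1$ and $f=\sum_{\ell\le n}\xi_\ell$. Then $\|f\|_\infty\le2(n+1)^3$.

Every complex $p$ with $p\cdot p=1$ has real $p_1,p_2$ after a rotation. It then equals $\mathsf b(w)(m,p_1,p_2,0)$, where $m^2=1+p_1^2+p_2^2$ and $w^{\pm1}=(p_0\pm p_3)/m$. So every $\Lambda$ in a compact set $B\subset L_{\mathbb C}$ can be written as $\Lambda_1\mathsf b(w)\Lambda_2k$ with $\Lambda_i\in L$, $k\in K_{\mathbb C}$, and all factors in compact sets.

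For functions of spin at most $n$, the supremum over a compact subset of $K_{\mathbb C}$ is at most $C^{n+1}$ times the supremum over $K$. Together with (c), this gives
$$\sup_B|f|\le C_B^{n+1}.\tag{7}$$

Consider the entire function
$$f_n(\Lambda_1,\Lambda_2)=\frac1{2\pi i}\oint f(\Lambda_1\mathsf b(w)\Lambda_2)\,w^{-n-1}\,dw.$$
Integrating over $|w|=n+1$ and using (c), we get $|f_n|\le C^{n+1}n^{-n}$ on a fixed neighbourhood of the identity in $L\times L$. This set is maximally totally real. Let $L_c$ be the image of $\mathrm{SU}(2)\times\mathrm{SU}(2)$ in $L_{\mathbb C}$. The two-constants theorem and (7) give an absolute $\theta\in(0,1)$ with
$$|f_n|\le C^{n+1}n^{-\theta n}\quad\text{on }L_c\times L_c.$$

Expand $f=\sum_\sigma\operatorname{tr}(c_\sigma\sigma(\cdot))$ over the irreducible representations $\sigma=(j,j')$ of $L_c$. Let $\mathcal P_n$ be spanned by the matrix coefficients with $j+j'=n$. For these $\sigma$, the weight $w^n$ of $\mathsf b(w)$ has multiplicity one. Schur orthogonality gives $\|c_\sigma\|_{\rm HS}\le\dim\sigma\cdot\sup_{L_c\times L_c}|f_n|$. Moreover, $\|\sigma(\Lambda)\|\le|\Lambda|^{2n}$. So the component $\xi^{(n)}$ of $f$ in $\mathcal P_n$ satisfies the bound in (b).

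All functions in $\mathcal P_n$ have spin at most $n$. Hence the entire function $\sum_n\xi^{(n)}$ has the same spin components as $\xi$, and it equals $\xi$ on $L$.

*Step 3: The general case.* Let $\mathcal L$ be a right-invariant Laplacian on the six-dimensional group $L$. A parametrix gives $\delta=\varphi_0+\mathcal L^2\varphi_1$, with $\varphi_i\in L^2$ supported near the identity. The functions $\varphi_i*\xi$ are localized in $\mathcal C_{2R}$ and bounded by $C\|\xi\|$. We apply Step 2 to them and use
$$\xi=\varphi_0*\xi+\mathcal L^2(\varphi_1*\xi).$$
Since $\mathcal L$ preserves $\mathcal P_n$ and has norm $O(n^2)$ on the coefficients $c_\sigma$, we obtain (b).

Finally, convolve $\xi$ on the right with non-negative $K$-finite approximate identities on $K$. The convolutions satisfy (c) by Step 1, and they converge to $\xi$ pointwise on $L_{\mathbb C}$. This proves (c). ∎

## B Proof of the division theorem

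We write $X,Y,\tilde Y$ for $X_1,Y_1,\tilde Y_1$ and put $\zeta=\bar z$. We need one elementary estimate. Let $\phi\in\mathcal D$ and $M\ge1$, and suppose $|\partial^\alpha m|\le M^{|\alpha|+1}\alpha!^{3/2}$ near $\operatorname{supp}\phi$. Then $m\phi\in\mathcal D$, and integration by parts gives $|\mathcal F(m\phi)(y)|\le CM\exp(-(|y|/CM)^{1/2})$. Hence
$$\|m\phi\|_*\le C_\phi\exp(C_\phi M^{1/2}).\tag{8}$$

*Step 1: Reduction to entire functions.* Suppose the theorem is false. Then, along a subsequence, there are unit vectors $\xi_N$ in the symplectic complements of the given subspaces, converging weakly to some $\xi$ with
$$\langle\Phi(X-z)^{-1}\tau,\epsilon\xi\rangle\ne0.\tag{9}$$
Replace $\xi_N$ by $\hat f\int\varphi(g)U(0,g)\xi_N\,dg$, where $f\in\mathcal D$ and $\varphi\in C_c^\infty(\mathrm{SL}_2(\mathbb C))$ are close to delta functions. After enlarging $\mathcal C=\mathcal C_R$ slightly, the orthogonality relations, (9) and $\tau\in\mathcal T(\mathcal C')$ still hold. In addition, we now have $\|\xi_N(\Lambda)\|\le C_te^{-t|\Lambda|^{1/2}}$ for all $t$, uniformly in $N$.

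For $\Lambda\in L$, we regard
$$h_N=\Phi^*\xi_N,\qquad h=\Phi^*\xi,\qquad k_N=(X-\zeta)^{-1}\Pi_Nh_N$$
as $\mathbb C^4$-valued functionals in $y$, and write $h(\Lambda)[\phi]$ for the value on $\phi\in\mathcal S$. By (2), these values are $O(e^{-t|\Lambda|^{1/2}}\|\phi\|_*)$ for all $t$. By assumption, they are localized in $\mathcal C_R$.

By Theorem 1.3(b), all three extend to entire functions of $\Lambda$. Moreover,
$$|h_N(\Lambda)[\phi]|\le C\exp(C|\Lambda|^c)\|\phi\|_*\tag{10}$$
uniformly in $N$, and $h_N(\Lambda)[\phi]\to h(\Lambda)[\phi]$ for all $\Lambda\in L_{\mathbb C}$.

The identity $(X-\zeta)k_N=(X^N\pm S_N)h_N$ extends to $L_{\mathbb C}$. Since $X-\zeta$ divides $X^N-\zeta^N$, there are entire $q_N$ with
$$h_N\pm\zeta^{-N}S_Nh_N=(X-\zeta)q_N.\tag{11}$$

*Step 2: The gluing term disappears.* Let $f^\nu(\Lambda)$ denote the $\nu$-th Laurent coefficient of $w\mapsto f(\Lambda\mathsf r(w))$. Under this rotation, $X$ is invariant, while $Y$ and $\tilde Y$ are multiplied by $w$ and $w^{-1}$. So the entries of $(S_Nh_N)^\nu$ are entries of $Y^Nh_N^{\nu-N}$ or of $\tilde Y^Nh_N^{\nu+N}$.

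Let $\Lambda$ vary in a compact set. By (10) and Cauchy's estimates,
$$|h_N^{\nu\mp N}(\Lambda)[\phi]|\le C_\delta\,\delta^N\|\phi\|_*\qquad\text{for every }\delta>0.$$
For $\phi\in\mathcal D$, estimate (8) gives $\|Y^N\phi\|_*\le C^N$, and likewise for $\tilde Y$. Hence, for fixed $\nu$,
$$\zeta^{-N}(S_Nh_N)^\nu(\Lambda)[\phi]\to0\tag{12}$$
locally uniformly in $\Lambda$. The convergence is also uniform over test functions $m\phi$ as in (8) with bounded $M$.

*Step 3: Division.* Let $\chi$ be a Gevrey function of order $3/2$ on $\mathbb C$ that equals $1$ near $\zeta$ and is supported in the disc of radius $|\zeta|/10$ around $\zeta$. With $X=X(\Lambda,\cdot)$ and $\phi\in\mathcal D$, define
$$(Qf)(\Lambda)[\phi]=f(\Lambda)\Big[\frac{1-\chi(X)}{X-\zeta}\phi\Big]+\frac1{2\pi i}\oint_{|t-1|=1/2}f(\Lambda\mathsf b(t))\Big[\frac{\chi(X)}{tX-\zeta}\phi\Big]\frac{dt}{t-1}.$$
The denominators are bounded away from zero on the relevant supports. So the two multipliers satisfy (8) with $M=C|\Lambda|$. Since $X(\Lambda\mathsf b(t),y)=tX(\Lambda,y)$, Cauchy's formula gives $Q((X-\zeta)q)=q$ for entire $q$.

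By (11) and (12), $q_N^\nu[\phi]\to(Qh^\nu)[\phi]$ pointwise and locally boundedly. So $Qh^\nu$ is entire, and $(X-\zeta)Qh^\nu=h^\nu$. We sum over $\nu$, using (10). Then $q:=Qh$ is entire, $(X-\zeta)q=h$, and for some $c'$,
$$|q(\Lambda)[\phi]|\le C_\phi\exp(C_\phi|\Lambda|^{c'}).\tag{13}$$
On $L$ we have $q[\phi]=h[\phi/(X-\zeta)]$. By (8), this decays faster than every power of $|\Lambda|$.

*Step 4: The quotient is localized.* We claim that
$$\int_L\epsilon\,e^{-ip\cdot x}\,u\,q[\phi]\,d\Lambda=0\qquad(x\in\mathcal C_R',\ u\in\mathcal P,\ \phi\in\mathcal D).$$
Since $\mathcal D$ is $\|\cdot\|_*$-dense in $\mathcal S$, this contradicts (9).

Write $x=\Lambda_1(x_0,0,0,x_3)$ with $\Lambda_1\in K$ and $x_3>R+|x_0|$. Disintegrate the Haar measure along the orbits $\Lambda(w)=\Lambda_1\mathsf b(w)\Lambda_2$, where $w\in\mathbb R^\times$ and $\epsilon(\Lambda_2)=1$. It suffices to show on each orbit that
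$$\int_{\mathbb R}g(w)\,\frac{dw}w=0,\qquad g(w)=\big(e^{-ip\cdot x}\,u\,q[\phi]\big)(\Lambda(w)).$$
For $\operatorname{Im}w\ge0$ and $\phi'\in\mathcal S$, Theorem 1.3(c) and the position of $x$ give some $\delta>0$ with
$$\big|\big(e^{-ip\cdot x}h[\phi']\big)(\Lambda(w))\big|\le C\|\phi'\|_*\exp\big(-\delta\operatorname{Im}w-\delta|\operatorname{Im}w^{-1}|\big).\tag{14}$$

On the orbit, $X=\alpha_+(y)w+\alpha_0(y)+\alpha_-(y)w^{-1}$ with real coefficients. Using a partition of unity, we may assume that $\phi$ has very small support. Then the lines $\mathbb R(\zeta-\alpha_0(y))$, $y\in\operatorname{supp}\phi$, meet the upper half-plane in the interior of a sector $\Sigma$ of opening less than $\pi/c'$, whose sides are not real.

For large $w$ in the closed upper half-plane outside the interior of $\Sigma$, the function $|X-\zeta|$ is bounded below on $\operatorname{supp}\phi$. So (8), with $M=C|w|$, and (14) give
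$$|g(w)|\le C\exp(C|w|^{1/2}-\delta\operatorname{Im}w).$$
In particular, $g$ is bounded on the sides of $\Sigma$ near infinity. By (13) and the Phragmén–Lindelöf principle, it is bounded for large $w\in\Sigma$ as well. The same argument applies near $0$, in the variable $-1/w$.

Thus $(w+w^{-1})^2g(w)$ is $O(\exp(C|w|^{1/2}+C|w|^{-1/2}))$ in the upper half-plane, and it is bounded on $\mathbb R^\times$. By Phragmén–Lindelöf, it is bounded in the upper half-plane. Cauchy's theorem now gives $\int_{\mathbb R}g(w)\,dw/w=0$. ∎
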